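\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\RR{\mathbb R}\def\MM{\mathbb M}\def\ZZ{\mathbb Z}
\def\C{\mathcal C}\def\HW{\mathcal HW}\def\eps{\varepsilon}
\def\id{\mathrm{id}}\def\dist{\mathrm{dist}}\def\cof{\mathrm{cof}\,}
\def\Wh{W_{\rm hom}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}\newtheorem{remark}{Remark}[section]

\title[Homogenization with limited extensibility]{Homogenization of singular integrals in three-dimensional hyperelasticity with limited extensibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove $\Gamma$-convergence to the multi-cell formula for periodic three-dimensional stored energies which confine the deformation gradient to a bounded convex set and blow up as its determinant tends to zero. The result holds at all strains and applies to frame-indifferent materials such as compressible Gent composites. For homogeneous materials of this kind, quasiconvexity yields lower semicontinuity and minimizers. Energies of Ogden type are covered as well. The main ingredient is a cut-off which respects both constraints and controls the Jacobian.
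\end{abstract}
\maketitle

\section{Introduction and main results}

Let $\Omega\subset\RR^3$ be a bounded Lipschitz domain and let $Y=]0,1[^3$. We write $\MM$ for the space of $3\times3$ matrices with the operator norm, and $\MM_+=\{\xi\in\MM:\det\xi>0\}$. We study the limit as $\eps\to0$ of
\begin{equation}
I_\eps(u)=\int_\Omega W\left(\frac x\eps,\nabla u(x)\right)dx,
\end{equation}
where $W:\RR^3\times\MM\to[0,+\infty]$ is Borel measurable and $Y$-periodic in $x$. The materials we have in mind can neither be stretched indefinitely nor be compressed to zero volume: for some bounded convex set $\C$,
\begin{equation}\label{constraints}
W(x,\xi)=+\infty\ \hbox{ if }\xi\notin\overline\C\cap\MM_+,\qquad W(x,\xi)\to+\infty\ \hbox{ as }\det\xi\to0^+.
\end{equation}

The theorem of Braides \cite{Br} and M\"uller \cite{Mu} needs polynomial growth, which excludes both conditions. Anza Hafsa and Mandallena \cite{AM} treated integrands with a bounded convex effective domain (see also \cite{AM11,DG}). They reach the determinant condition by placing the whole domain inside $\MM_+$. Such a domain is never frame-indifferent, since the mean of $R\xi$ over $R\in SO(3)$ is zero; compare \cite[Remark 8.1]{AMZ}. For frame-indifferent energies with a determinant constraint, Neukamm and Sch\"affner \cite{NS} handle small loads. Ruf and Sch\"affner \cite{RS} prove the upper bound for incompressible materials and point out that no $\Gamma$-convergence theorem is available.

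Difficulties remain even when $W$ does not depend on $x$. Existence of minimizers for quasiconvex $W$ is Problem 1 of Ball \cite{Ba02}. The relaxation theorem of Conti and Dolzmann \cite{CD} assumes a polyconvex envelope, and relaxation under a locking constraint \cite{BKS} leaves the determinant free. The common obstacle is that boundary values cannot be changed by convex combinations. Substitutes exist in the plane for bi-Lipschitz and quasiconformal maps \cite{BK,BKa}, but they do not preserve a prescribed bound on the gradient. We remove this obstacle in dimension three.

\subsection{Main results}
Let $\C\subset\MM$ be an open convex set containing $0$, which is either bounded or equal to $\MM$. Let $p\in]3,+\infty[$ and $s\ge0$. The singular behavior is described by a function $G:\MM\to[1,+\infty]$, finite exactly on $\MM_+$, such that:
\begin{itemize}
\item[(G$_1$)] $G$ is a convex lower semicontinuous function of $(\xi,\cof\xi,\det\xi)$, and $G(\xi)\ge|\xi|^p$;
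\item[(G$_2$)] for every $R>0$ there is $C_R$ such that $G(A\xi B)\le C_R(\det AB)^{-s}G(\xi)$ for all $A,B,\xi\in\MM_+$ with $|A||B|\le R$;
\item[(G$_3$)] either $s<\frac12$, or $G(\xi)\ge c|\xi|^4/\det\xi$ on $\overline\C\cap\MM_+$ for some $c>0$.
\end{itemize}
On $W$ we make the following assumptions, for all $x\in\RR^3$:
\begin{itemize}
\item[(H$_1$)] there is $\omega:[\frac12,1[\to[0,+\infty[$, with $\omega(t)\to0$ as $t\to1$, such that $1+W(x,t\xi)\le(1+\omega(t))(1+W(x,\xi))$ for all $\xi$;
\item[(H$_2$)] for every $t\in]0,1[$ there is $C(t)$ such that $W(x,\xi)\le C(t)G(\xi)$ on $t\C$;
\item[(H$_3$)] $1+W(x,\xi)\ge cG(\xi)$ for some $c>0$, and $W(x,\xi)=+\infty$ if $\xi\notin\overline\C$.
\end{itemize}

\begin{remark}
If $\C$ is bounded, maps of finite energy lie in $W^{1,\infty}$, and $W$ may blow up at any rate near $\partial\C$. The model case is then $G(\xi)=1+|\xi|^p+\theta(\det\xi)$, where $\theta(J)=(\ln^-J)^m$ with $m\ge1$, or $\theta(J)=J^{-s}$ with $0<s<\frac12$ or $s\ge1$. The powers $\frac12\le s<1$ are not covered. Neither are incompressible materials, nor sets $\C$ depending on $x$.
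\end{remark}

Sobolev maps take values in $\RR^3$ and are identified with their continuous representatives. We set $l_\xi(x)=\xi x$, $\|x\|=\max_i|x_i|$ and $Q_t=\{\|x\|\le t\}$. Define
\[
\HW(\xi)=\inf_{n\ge1}\frac1{n^3}\inf\left\{\int_{nY}W(x,\xi+\nabla\phi)\,dx:\phi\in W^{1,p}_0(nY)\right\},
\]
and let $\Wh$ be the lower semicontinuous envelope of $\HW$. Assumptions (G$_1$)--(G$_3$) are in force throughout.

\begin{theorem}\label{main}
Assume {\rm(H$_1$)--(H$_3$)}. Then $I_\eps$ $\Gamma$-converges on $W^{1,p}(\Omega)$, with respect to $L^1$-convergence, to
\[
I_{\rm hom}(u)=\int_\Omega\Wh(\nabla u)\,dx.
\]
On $\C\cap\MM_+$ the function $\Wh$ is finite, continuous and equal to $\HW$.
\end{theorem}

\begin{theorem}[Dirichlet boundary conditions]\label{dirichlet}
Assume in addition that $\Omega$ is convex, and let $\xi_0\in\C\cap\MM_+$. Then the same convergence holds when $I_\eps$ and $I_{\rm hom}$ are set to $+\infty$ outside $l_{\xi_0}+W_0^{1,p}(\Omega)$.
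\end{theorem}

\begin{corollary}
Let $W$ be independent of $x$ and satisfy {\rm(H$_1$)--(H$_3$)}. The functional $I(u)=\int_\Omega W(\nabla u)\,dx$ is $L^1$-lower semicontinuous on $W^{1,p}(\Omega)$ if and only if $W$ is lower semicontinuous and
\[
W(\xi)\le\int_YW(\xi+\nabla\phi)\,dx\qquad\hbox{for all }\xi\in\MM,\ \phi\in W^{1,p}_0(Y).
\]
In that case $I$ has a minimizer in $u_0+W_0^{1,p}(\Omega)$ whenever $I(u_0)<+\infty$.
\end{corollary}

For bounded $\C$ only Lipschitz $\phi$ matter, so this is Morrey's quasiconvexity.

\begin{proof}
The $\Gamma$-limit of a constant sequence is its lower semicontinuous envelope. Hence $I$ is lower semicontinuous if and only if $W=\Wh$, which is the stated condition. Existence follows by the direct method.
\end{proof}

Both theorems rest on the following cut-off. Its constant does not depend on the thickness of the shell.

\begin{theorem}\label{cutoff}
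For every $\xi\in\overline\C\cap\MM_+$ there is $C_\xi$ with the following property. Let $\tau\in[\frac12,1[$ and $V=\{a<\|x\|<b\}$ with $0<a<b$. Let $\Sigma_0,\Sigma_1$ be the two components of $\partial V$, in either order. Let $u_j\in W^{1,p}(V)$ satisfy
\[
\nabla u_j\in\overline\C\hbox{ a.e.},\qquad\sup_j\int_VG(\nabla u_j)\,dx<+\infty,\qquad u_j\to l_\xi\hbox{ uniformly}.
\]
Then for $j$ large there is $v_j\in W^{1,p}(V)$, equal to $\tau l_\xi$ near $\Sigma_0$ and to $\tau u_j$ near $\Sigma_1$, such that
\[
\nabla v_j\in\tfrac{1+\tau}2\,\C\hbox{ a.e.},\qquad\int_VG(\nabla v_j)\,dx\le C_\xi\int_VG(\nabla u_j)\,dx.
\]
\end{theorem}

\subsection{Organization of the paper}
Section \ref{appl} applies the results to Gent and Ogden materials. Section \ref{prop} collects properties of $\HW$. In Section \ref{proofs} we deduce Theorems \ref{main} and \ref{dirichlet} from Theorem \ref{cutoff}, using radial scaling and blow-up as in \cite{AM}, and a covering argument as in \cite{CD,RS}.

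Theorem \ref{cutoff} is proved in Section \ref{cut}, in three steps. First, the deformation is pulled back by an immersion of the $2$-skeleton of a Whitney triangulation, so that its oscillations die out along a surface. This is a variant of the torus trick \cite{EK} and of Sullivan's Lipschitz version of it \cite{Su}. Secondly, the tetrahedra are filled. The classical fillings compose with the inverse map, which would destroy the bound on the gradient, so we collapse the interior instead. The cost is estimated in Section \ref{shrink}, by means of normal surfaces and Brown's proof of the Schoenflies theorem \cite{Bro}. Thirdly, the loss in the Lipschitz constant is removed by a diffeomorphism which contracts strongly on a separating wall. It comes from holonomic approximation \cite{EM}.

The closest precedent for the first two steps is the recent solution of the three-dimensional Ball--Evans problem \cite{OA}, which also uses immersed $2$-skeleta, collapsed balls and normal surfaces. That theorem controls neither a singular function of the Jacobian nor the gradient pointwise, and we do not use it.

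\section{Periodic homogenization of Gent and Ogden materials}\label{appl}

Let $J_m>0$ and $\C=\{\xi:\mathrm{tr}(\xi^T\xi)<3+J_m\}$. Let $\mu,\kappa$ be $Y$-periodic Borel functions lying between two positive constants. The compressible form of Gent's energy \cite{Ge} is
\begin{equation}\label{gent}
W(x,\xi)=-\frac{\mu(x)J_m}2\ln\left(1-\frac{\mathrm{tr}(\xi^T\xi)-3}{J_m}\right)-\mu(x)\ln\det\xi+\kappa(x)U(\det\xi)
\end{equation}
on $\C\cap\MM_+$, and $W=+\infty$ elsewhere. We let $U(J)$ be any of
\[
(J-1)^2,\qquad\tfrac12(J^2-1)-\ln J,\qquad(\ln J)^2,\qquad J^s+J^{-s}-2\quad(s\ge1).
\]

\begin{theorem}
Theorems \ref{main} and \ref{dirichlet} apply to \eqref{gent}. The density $\Wh$ is frame-indifferent. Its effective domain is $\C\cap\MM_+$, and it tends to $+\infty$ at the boundary of this set.
\end{theorem}

\begin{proof}
Take $p=4$ and $G=1+|\xi|^4+\theta(\det\xi)$, where $\theta(J)$ is respectively $\ln^-J$, $\ln^-J$, $(\ln^-J)^2$ or $J^{-s}$. In the logarithmic cases (G$_2$) holds with $s=\frac14$. Conditions (G$_1$)--(G$_3$), (H$_2$) and (H$_3$) are immediate.

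The first two terms of \eqref{gent} have a nonnegative sum, and the first one decreases when $\xi$ is replaced by $t\xi$. Together with $|JU'(J)|\le C(1+U(J))$, this gives (H$_1$).

Frame indifference passes to $\HW$ and to its envelope. The first term of \eqref{gent} dominates a convex function of $\xi$ which blows up at $\partial\C$. By Jensen's inequality so does $\Wh$. Lemma \ref{HW} gives the remaining claims.
\end{proof}

\begin{remark}\label{ogden}
For $\C=\MM$ one may take $G=1+|\xi|^p+|\cof\xi|^q+\theta(\det\xi)$ with $p>3$ and $q\ge1$. Here $\theta$ may be logarithmic, or $\theta(J)=J^{-s}$ with $s<\frac12$ or $\frac4p+\frac1s\le1$. In this case the proof of Theorem \ref{cutoff} works with $\tau=1$. So (H$_1$) can be dropped, and recovery sequences have the boundary values of their limit, whatever these are.
\end{remark}

\section{Some properties of $\HW$}\label{prop}

In this section and the next we assume (H$_1$)--(H$_3$) and replace $W$ by $1+W$. Thus $W\ge cG$ and $W(x,t\xi)\le(1+\omega(t))W(x,\xi)$. By (G$_2$), $G$ is locally bounded on $\MM_+$. We write $\C_+=\C\cap\MM_+$.

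\begin{lemma}\label{HW}
\begin{itemize}
\item[(i)] $\HW\ge\Wh\ge cG$, and $\Wh=+\infty$ outside $\overline\C$. On $t\C$ we have $\HW\le C(t)G$.
\item[(ii)] For $\xi\in\C_+$ and $U$ bounded and open, there are $v_\eps\in l_\xi+W_0^{1,p}(U)$, converging uniformly to $l_\xi$, with $\limsup_\eps\int_UW(\frac x\eps,\nabla v_\eps)\,dx\le|U|\HW(\xi)$.
\item[(iii)] $\HW$ is continuous on $\C_+$.
\item[(iv)] $\HW(\tau\xi)\le(1+\omega(\tau))\Wh(\xi)$ for all $\xi\in\MM$ and $\tau\in[\frac12,1[$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The lower bounds follow from Jensen's inequality, since minors are null Lagrangians. For the upper bound take $\phi=0$.

(ii) Extend a nearly optimal $\phi\in W^{1,p}_0(nY)$ periodically. Use $l_\xi+\eps\phi(\cdot/\eps)$ on the cubes $\eps n(z+Y)$, $z\in\ZZ^3$, contained in $U$, and $l_\xi$ elsewhere. Since $W(\cdot,\xi)$ is bounded, a diagonal argument concludes.

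(iii) Fix $\xi\in\C_+$, a compact neighborhood $\mathcal N\subset\C_+$ of $\xi$, and $\delta>0$. Let $\varphi\in C_c^\infty(Y;[0,1])$ equal $1$ on a cube $U$ of volume $1-\delta$. For $\zeta,\zeta'$ close enough to $\xi$, the map $\varphi l_\zeta+(1-\varphi)l_{\zeta'}$ has its gradient in $\mathcal N$. Inside $U$, replace it by the maps given by (ii) with $\eps=1/n$. This yields
\[
\HW(\zeta')\le\HW(\zeta)+\delta\sup_{\RR^3\times\mathcal N}W,
\]
and $\zeta,\zeta'$ can be exchanged.

(iv) Scaling competitors gives $\HW(\tau\zeta)\le(1+\omega(\tau))\HW(\zeta)$ for all $\zeta$. If $\Wh(\xi)<+\infty$, then $\tau\xi\in\C_+$ by (i). Let $\zeta\to\xi$ with $\HW(\zeta)\to\Wh(\xi)$, and use (iii).
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{dirichlet}}\label{proofs}

We write $\tau'=\frac{1+\tau}2$.

\subsection{Proof of the $\Gamma$-$\liminf$}
Let $u_\eps\to u$ in $L^1$ along a sequence $\eps\to0$ for which $I_\eps(u_\eps)$ has a finite limit. Then $u_\eps\to u$ uniformly and weakly in $W^{1,p}$. Hence $\nabla u\in\overline\C$ a.e., $u$ has the boundary values of $u_\eps$ in the Dirichlet case, and $G(\nabla u)\in L^1$ by lower semicontinuity of polyconvex integrals \cite{Ba77}.

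Up to a subsequence, $W(\frac x\eps,\nabla u_\eps)\,dx$ converges weakly$^*$ to a measure $\mu$. Let $g$ be the density of its absolutely continuous part. It suffices to show that $g\ge\Wh(\nabla u)$ a.e.

At almost every $x_0$, the map $u$ is differentiable, $\xi=\nabla u(x_0)\in\overline\C\cap\MM_+$, and the rescaled measures $r^{-3}\mu(x_0+r\,\cdot)$ converge to $g(x_0)\,dx$. A diagonal argument gives $\eps_j\to0$, integers $n_j$ with $r_j=n_j\eps_j\to0$, and points $x_j\in\eps_j\ZZ^3$, such that the maps $w_j(x)=(u_{\eps_j}(x_j+r_jx)-u(x_0))/r_j$ satisfy, on $Q_2$,
\[
w_j\to l_\xi\hbox{ uniformly},\qquad W(n_jx,\nabla w_j)\,dx\stackrel{*}{\rightharpoonup}g(x_0)\,dx.
\]
Apply Theorem \ref{cutoff} in $V=\{1-\delta<\|x\|<1\}$ with $\Sigma_0=\partial Q_1$, and extend $v_j$ by $\tau w_j$ on $Q_{1-\delta}$. After rescaling, $v_j$ is a competitor for $\HW(\tau\xi)$. Therefore
\[
8\,\HW(\tau\xi)\le(1+\omega(\tau))\int_{Q_1}W(n_jx,\nabla w_j)\,dx+\frac{C(\tau')C_\xi}c\int_VW(n_jx,\nabla w_j)\,dx.
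\]
Letting $j\to\infty$ and then $\delta\to0$, we get $\HW(\tau\xi)\le(1+\omega(\tau))g(x_0)$. Letting $\tau\to1$, we get $\Wh(\xi)\le g(x_0)$.\qed

\subsection{Proof of the $\Gamma$-$\limsup$}

\begin{proposition}\label{upper}
Let $u\in W^{1,p}(\Omega)$ with $I_{\rm hom}(u)<+\infty$, and let $\tau\in[\frac12,1[$. There are $u_\eps\in\tau u+W_0^{1,p}(\Omega)$, converging uniformly to $\tau u$, such that
\[
\limsup_{\eps\to0}I_\eps(u_\eps)\le\int_\Omega\HW(\tau\nabla u)\,dx\le(1+\omega(\tau))I_{\rm hom}(u).
\]
\end{proposition}

\begin{proof}
The last inequality is Lemma \ref{HW}(iv). By Lemma \ref{HW}(i), $\nabla u\in\overline\C$ a.e.\ and $G(\nabla u)\in L^1$. By (H$_2$) and (G$_2$), the functions $H=\HW(\tau\nabla u)$ and $W(\frac\cdot\eps,\tau\nabla u)$ are bounded by $C'G(\nabla u)$, with $C'$ independent of $\eps$.

Fix $\alpha>0$. Let $x_0$ be a Lebesgue point of $H$ and of $G(\nabla u)$, at which $u$ is differentiable with $\xi=\nabla u(x_0)\in\overline\C\cap\MM_+$. Choose $V=\{1-\delta<\|x\|<1\}$ so thin that $C(\tau')C_\xi G(\xi)|V|<\alpha$. Apply Theorem \ref{cutoff} to $u_j(x)=j(u(x_0+x/j)-u(x_0))$, now with $\Sigma_0=\partial Q_{1-\delta}$. The maps $v_j$ are bounded in $W^{1,p}(V)$, hence uniformly bounded.

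Scale back, and fill the inner cube by Lemma \ref{HW}(ii) for the matrix $\tau\xi$. For all large $j$ we obtain, on the cube $Q=x_0+Q_{1/j}$, maps $u^Q_\eps$ equal to $\tau u$ on $\partial Q$ with
\[
\limsup_{\eps\to0}\|u_\eps^Q-\tau u\|_\infty\le\alpha,\qquad\limsup_{\eps\to0}\int_QW\left(\frac x\eps,\nabla u^Q_\eps\right)dx\le\int_Q(H+\alpha)\,dx.
\]
By Vitali's theorem there are finitely many disjoint cubes of this kind, outside which the integral of $C'G(\nabla u)$ is at most $\alpha$. Use $u_\eps^Q$ in these cubes and $\tau u$ elsewhere. A diagonal argument as $\alpha\to0$ ends the proof.
\end{proof}

The $\Gamma$-$\limsup$ is lower semicontinuous, so Theorem \ref{main} follows by letting $\tau\to1$.

For Theorem \ref{dirichlet}, let $u\in l_{\xi_0}+W^{1,p}_0(\Omega)$ have finite homogenized energy. To simplify notation assume $0\in\Omega$. For $\lambda<1$, apply Proposition \ref{upper} to $\lambda u(\cdot/\lambda)$ on $\lambda\Omega$. Extend the resulting maps to $\Omega$ by $(1-(1-\tau)\varphi)l_{\xi_0}$, where $\varphi\in C_c^\infty(\Omega)$ equals $1$ on $\lambda\overline\Omega$. For $\tau$ close to $1$, the gradient of the extension stays in a fixed compact neighborhood of $\xi_0$ in $\C_+$. The added energy is therefore at most $C|\Omega\setminus\lambda\Omega|$. Let $\tau\to1$ and then $\lambda\to1$.\qed

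\section{Proof of Theorem \ref{cutoff}}\label{cut}

From now on $c$ and $C$ denote positive constants depending only on $p$ and $s$. A map $w\in W^{1,p}(U)$ is called \emph{admissible} if $\det\nabla w>0$ a.e.\ and, in case $s\ge\frac12$, $|\nabla w|^4/\det\nabla w\in L^1(U)$.

By the area formula, a Sobolev map with positive Jacobian pulls null sets back to null sets. So the chain rule holds when it is composed with locally bi-Lipschitz maps on either side. We also use the following consequence of truncation.
\begin{itemize}
\item[(T)] Let a continuous function vanish on a closed set. If it is locally Sobolev off this set, with gradient in $L^p$, then it is locally $W^{1,p}$ across the set.
\end{itemize}

\begin{definition}
A map $v$ is a \emph{$\Lambda$-copy on $E$} of $w\in W^{1,p}(U)$ if there are Borel maps $\chi:E\to U$ and $A,B:E\to\MM_+$ such that
\begin{gather*}
\nabla v=A\,\nabla w(\chi)\,B\quad\hbox{and}\quad|A||B|\le\Lambda\quad\hbox{a.e.\ in }E,\\
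\int_E(\det AB)^{-s}f(\chi)\,dx\le\Lambda\int_Uf\,dx\quad\hbox{for all Borel }f\ge0.
\end{gather*}
\end{definition}

Since $\det AB\le\Lambda^3$, a copy has its gradient in $L^p(E)$. Moreover, by (G$_2$),
\begin{equation}\label{copy}
\|\nabla v\|_{L^\infty(E)}\le\Lambda\|\nabla w\|_{L^\infty(U)},\qquad\int_EG(\nabla v)\,dx\le\Lambda C_\Lambda\int_UG(\nabla w)\,dx.
\end{equation}

\subsection{Filling a cube}
Let $S=\{1<\|x\|<4\}$. We consider maps $w$ such that, for some $M\ge100$,
\begin{equation}\label{standing}
w\hbox{ is admissible on }S,\qquad\|\nabla w\|_{L^p(S)}\le M,\qquad|w-\id|\le1/M.
\end{equation}
For $t\in[2,3]$ define the compact set
\[
Z(t)=Q_1\cup\{x\in S:\|w(x)\|\le t\}.
\]
It satisfies $Q_{t-1/M}\subset Z(t)\subset Q_{t+1/M}$. Put $e=1$ if $s<\frac12$, and $e=3$ otherwise. In both cases
\begin{equation}\label{exponent}
3s<e(1+s).
\end{equation}
The next lemma is proved in Section \ref{shrink}.

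\begin{lemma}\label{shrinking}
There is $a=a(p)\ge1$ with the following property. Assume \eqref{standing}. Let $2\le t'<t''\le3$ and $0<r<1$, and set $K=\exp(a(t''-t')^{-a})$. Then there is a homeomorphism $\phi$ of $\RR^3$, equal to the identity outside $Z(t'')$, such that
\[
\mathrm{Lip}\,\phi\le K,\qquad\mathrm{Lip}\,\phi^{-1}\le K/r,\qquad\det\nabla\phi\le Kr^e\ \hbox{ a.e.\ in }Z(t').
\]
\end{lemma}

The constant $K$ is very large. It can be afforded because volume gains accumulate when the lemma is iterated.

\begin{proposition}\label{filling}
Under \eqref{standing} there is $v\in W^{1,p}(\mathrm{int}\,Q_4)$ which equals $w$ outside $Z(3)$, maps $Z(3)$ into $Q_3$, and is a $C$-copy of $w$ on $\mathrm{int}\,Q_4$.
\end{proposition}

\begin{proof}
For $k\ge1$ set
\[
t_k=2+\tfrac1k,\quad Z_k=Z(t_k),\quad K_k=\exp\big(a(k^2+k)^a\big),\quad P_k=K_1\cdots K_k,
\]
and $P_0=1$. Since $\ln P_k$ is asymptotic to a multiple of $k^{2a+1}$,
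\begin{equation}\label{ratio}
\ln P_{k+1}/\ln P_k\to1.
\end{equation}
Let $N=N(s)$ be a large number, fixed below.

\emph{Step 1: collapsing the source.} Let $\phi_k$ be given by Lemma \ref{shrinking} with $t'=t_{k+1}$, $t''=t_k$ and $r=K_k^{-N}$. Put $\Phi_k=\phi_1\circ\dots\circ\phi_k$. Each $\phi_k$ preserves $Z_j$ for $j\le k$. So when $\Phi_k$ is evaluated at a point of $Z_k$, the argument of $\phi_j$ lies in $Z_{j+1}$ for every $j<k$. It follows that
\begin{equation}\label{Phi}
\mathrm{Lip}\,\Phi_k^{-1}\le P_k^{N+1},\qquad\det\nabla\Phi_k\le P_k^3P_{k-1}^{-eN}\ \hbox{ a.e.\ in }Z_k.
\end{equation}
The compact sets $X_k=\Phi_k(Z_k)$ satisfy $X_1=Z_1$ and $X_{k+1}=\Phi_k(Z_{k+1})\subset\mathrm{int}\,X_k$. For $N>3$ their intersection $X$ is null, by \eqref{ratio} and \eqref{Phi}.

Outside $Z_{k+1}$ we have $\Phi_{k+1}=\Phi_k$. Hence the $\Phi_k$ define a locally bi-Lipschitz homeomorphism $\Phi:\RR^3\setminus Z(2)\to\RR^3\setminus X$. It maps $Z_k\setminus Z_{k+1}$ onto $X_k\setminus X_{k+1}$, and it is the identity outside $Z_1$.

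\emph{Step 2: collapsing the target.} Let $\lambda_k=(P_1/P_k)^{N+2}$. For $\|y\|>2$ set $\Psi(y)=\psi(\|y\|)y/\|y\|$, where $\psi(t)=t$ for $t\ge3$, $\psi(t_k)=3\lambda_k$, and $\psi$ is affine on each $[t_{k+1},t_k]$. Since $\lambda_k\ge2\lambda_{k+1}$,
\[
|\nabla\Psi|\le Ck^2\lambda_k,\qquad\det\nabla\Psi\ge\lambda_{k+1}^3\qquad\hbox{a.e.\ in }\{t_{k+1}<\|y\|<t_k\}.
\]

\emph{Step 3: the filling.} Define $v=\Psi\circ w\circ\Phi^{-1}$ off $X$, and $v=0$ on $X$. Since $\|v\|\le3\lambda_k$ on $X_k$, the map $v$ is continuous. Take $\chi=\Phi^{-1}$, $A=\nabla\Psi(w(\chi))$ and $B=\nabla\Phi^{-1}$. On $X_k\setminus X_{k+1}$,
\[
|A||B|\le Ck^2\lambda_kP_k^{N+1}=CP_1^{N+2}k^2/P_k,
\]
which is bounded in $k$. A change of variables and \eqref{Phi} give
\[
\int_{X_k\setminus X_{k+1}}(\det AB)^{-s}f(\chi)\,dx\le\gamma_k\int_{Z_k\setminus Z_{k+1}}f\,dx,\qquad\gamma_k=\lambda_{k+1}^{-3s}\big(P_k^3P_{k-1}^{-eN}\big)^{1+s}.
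\]
By \eqref{ratio},
\[
\frac{\ln\gamma_k}{\ln P_k}\longrightarrow N\big(3s-e(1+s)\big)+3+9s.
\]
By \eqref{exponent} we can fix $N>3$ so that this limit is negative. Then $\sup_k\gamma_k\le C$. Summing over $k$ shows that $v$ is a $C$-copy of $w$, and $v\in W^{1,p}$ by (T).
\end{proof}

\subsection{A cut-off with a fixed loss}

\begin{proposition}\label{rough}
There is $\Lambda=\Lambda(p,s)>100$ with the following property. Let $\Gamma\subset\RR^3$ be closed with compact nonempty boundary, let $\delta>0$, and let $L=\{\dist(\cdot,\partial\Gamma)<\Lambda\delta\}$. Let $w_j$ be admissible on $L$, bounded in $W^{1,p}(L)$ and uniformly convergent to $\id$. Then for $j$ large there is $\tilde w_j\in W^{1,p}(L)$ such that:
\begin{itemize}
\item[(i)] $\tilde w_j=\id$ on $L\cap\Gamma$, and $\tilde w_j=w_j$ where $\dist(\cdot,\Gamma)>50\delta$;
\item[(ii)] $|\tilde w_j-\id|\le\Lambda\delta$;
\item[(iii)] $\tilde w_j$ is a $\Lambda$-copy of $w_j$ on $L\setminus\Gamma$.
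\end{itemize}
\end{proposition}

We use the following case of the Smale--Hirsch theorem \cite{Hi,EM}. Let $\sigma\subset\RR^3$ be a simplex of dimension $1$ or $2$. Let $\Theta$ be a smooth map with positive Jacobian near $\partial\sigma$, and let $F:\sigma\to\MM_+$ be a continuous extension of $\nabla\Theta|_{\partial\sigma}$. Then the germ of $\Theta$ along $\partial\sigma$ extends to a smooth map with positive Jacobian near $\sigma$, such that $\nabla\Theta|_\sigma$ is homotopic to $F$ relative to $\partial\sigma$.

\begin{proof}
By scaling we may take $\delta=1$.

\emph{Step 1: a triangulation.} Tile $\RR^3\setminus\Gamma$ by the maximal closed dyadic cubes whose side is at most $1$ and at most a tenth of their distance to $\Gamma$. The sides of touching cubes have ratio at most $2$, and the cubes at distance more than $30$ from $\Gamma$ are unit cubes. Subdivide this cell complex barycentrically.

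For a vertex $z$, let $\ell(z)$ be the smallest side of a cube containing $z$, and let $m(z)$ be a point of $\frac12\ZZ^3$ nearest to $z$. Set
\[
\Theta_z(x)=m(z)+(x-z)/\ell(z).
\]
If $\dist(z,\Gamma)>40$, then $\Theta_z=\id$.

Call two simplices equivalent if some map $x\mapsto2^kx+b$ takes one to the other and matches the maps $\Theta_z$ at their vertices, up to a common translation of the target. The equivalence classes belong to a finite list which does not depend on $\Gamma$.

\emph{Step 2: an immersion near the $2$-skeleton.} Put $\Theta=\Theta_z$ near each vertex $z$. Extend $\Theta$ along the edges by the Smale--Hirsch theorem, with $F$ taking values in the positive multiples of the identity. On the boundary of each triangle, $\nabla\Theta$ is then null-homotopic in $\MM_+$. So $\Theta$ extends along the triangles too.

We make one choice for each equivalence class. If the maps $\Theta_z$ at the vertices of a simplex coincide, we choose this affine map. After shrinking neighborhoods, the pieces define a single map $\Theta$ near the $2$-skeleton.

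By finiteness, the following holds for every tetrahedron $T$, of diameter $\ell_T$, and every $x$ within distance $c\ell_T$ of $\partial T$. The map $\Theta$ is a diffeomorphism on $B(x,c\ell_T)$, the image of this ball contains $B(\Theta(x),1/C)$, and on this ball
\[
|\nabla\Theta|\le C/\ell_T,\qquad|(\nabla\Theta)^{-1}|\le C\ell_T,\qquad|\Theta-\id|\le C.
\]

\emph{Step 3: lifting and filling.} Let $T$ be a tetrahedron with a vertex within distance $40$ of $\Gamma$. If $\Lambda$ is large, the $\Theta$-images of the above balls lie in $L$. For $j$ large, independently of $T$, we define $\hat w_j(x)$ near $\partial T$ as the point of $B(x,c\ell_T)$ such that
\[
\Theta(\hat w_j(x))=w_j(\Theta(x)).
\]
These definitions agree on adjacent tetrahedra, and
\[
\nabla\hat w_j=\nabla\Theta(\hat w_j)^{-1}\,\nabla w_j(\Theta)\,\nabla\Theta,\qquad|\hat w_j-\id|\le C\ell_T\|w_j-\id\|_\infty.
\]
The map $\hat w_j$ is defined on $T\setminus T'$, where $T'$ is a concentric homothetic copy of $T$ with a fixed ratio. There $\Theta$ has bounded multiplicity. So, with $x_T$ the barycenter of $T$,
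\begin{equation}\label{mult}
\int_{T\setminus T'}f(\Theta)\,dx\le C|T|\int_{L\cap B(x_T,C)}f\,dx\qquad(f\ge0).
\end{equation}

Let $H_T$ be a homeomorphism of $\RR^3$, radial about $x_T$, which takes $(T,T')$ to $(Q_4,Q_1)$ and is such that $\ell_TH_T$ is $C$-bi-Lipschitz. The maps $H_T\circ\hat w_j\circ H_T^{-1}$ are admissible on $S$. By \eqref{mult} they are bounded in $W^{1,p}(S)$, uniformly in $T$ and $j$. They converge to $\id$ uniformly, and uniformly in $T$. Thus they all satisfy \eqref{standing} for $j$ large.

Fill them by Proposition \ref{filling} and conjugate back. This defines $\tilde w_j$ on $T$, equal to $\hat w_j$ near $\partial T$, with $|\tilde w_j-\id|\le C\ell_T$. We obtain $\nabla\tilde w_j=A\nabla w_j(\chi)B$ with $|A||B|\le C$ and, by \eqref{mult},
\[
\int_T(\det AB)^{-s}f(\chi)\,dx\le C|T|\int_{L\cap B(x_T,C)}f\,dx.
\]

Near the boundaries of the remaining tetrahedra $\Theta=\id$, and in these tetrahedra we keep $w_j$. The tetrahedra whose barycenters lie within distance $C$ of a given point have bounded total volume. So summing over $T$ gives (iii).

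Finally, $|\tilde w_j-\id|\le C\dist(\cdot,\Gamma)$. By (T), the extension of $\tilde w_j$ by the identity on $\Gamma$ lies in $W^{1,p}(L)$.
\end{proof}

\subsection{Contraction along a wall}
Let $U\subset\RR^3$ be an affine image of a cubical shell, and let $K_0,K_1$ be the two components of its complement. An open set $O\subset U$ is a \emph{wall} if it contains the boundary of a closed set $\Gamma$ with $K_0\subset\Gamma$ and $\Gamma\cap K_1=\emptyset$.

\begin{lemma}\label{wall}
Let $t_0\in]0,1[$ and $\eta>0$. There are a wall $O$, a function $t:\RR^3\to[t_0,1]$ equal to $t_0$ on $O$, and a smooth map $h:\RR^3\to\RR^3$ equal to the identity outside a compact subset of $U$, such that $|\nabla h-tI|\le\eta$ everywhere.
\end{lemma}

\begin{proof}
The holonomic approximation theorem \cite[Theorem 3.1.1]{EM} says the following. Given a section of a jet bundle and a polyhedron of positive codimension, the section can be approximated by the jet of a smooth map near the image of the polyhedron under a $C^0$-small diffeomorphism. We apply it on the torus $\RR^3/\ZZ^3$, to the $1$-jet with value $0$ and derivative $-I$, and to the $2$-skeleton of the cubical grid.

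We obtain a smooth periodic map $F:\RR^3\to\RR^3$ and a periodic tiling of $\RR^3$ by bounded closed cells, such that $|\nabla F+I|<\eta/3$ on an open set $\mathcal O$ containing the boundaries of all the cells. Put $\beta=\|\nabla F\|_\infty+1$.

Let $O$ be any wall, with its set $\Gamma$, and let $\varphi\in C_c^\infty(O;[0,1])$ equal $1$ near $\partial\Gamma$. For $n$ large, the map $F_n=\varphi F(n\,\cdot)/n$ satisfies $|\nabla F_n|\le\beta$. Scale the tiling by $1/n$ and let $\Gamma'$ be the union of the cells that meet $\Gamma$. The boundary of $\Gamma'$ lies in $\mathcal O/n$ and within distance $O(1/n)$ of $\partial\Gamma$. So for $n$ large
\[
O'=\mathrm{int}\{\varphi=1\}\cap(\mathcal O/n)
\]
is again a wall, and $|\nabla F_n+I|<\eta/3$ on $O'$.

Repeat this $m\ge2\beta/\eta$ times, starting from $O_0=U$. We get walls $O_0\supset\dots\supset O_m$ and maps $F^i\in C_c^\infty(O_{i-1};\RR^3)$, with $|\nabla F^i|\le\beta$ everywhere and $|\nabla F^i+I|<\eta/3$ on $O_i$. Set
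\[
h=\id+\frac{1-t_0}m\sum_{i=1}^mF^i,\qquad t=1-\frac{1-t_0}m\sum_{i=1}^m\mathbf 1_{O_i}.
\]
On $O_i\setminus O_{i+1}$ only $F^1,\dots,F^{i+1}$ contribute. Hence $|\nabla h-tI|\le\eta/3+\beta/m\le\eta$, and we take $O=O_m$.
\end{proof}

\subsection{End of the proof}
Suppose first that $\C$ is bounded. Choose $\rho,R>0$ with $B(0,\rho)\subset\frac12\C$ and $\C\subset B(0,R)$. Then choose $t_0\in]0,1[$ and $\eta>0$ such that
\[
2t_0\Lambda|\xi||\xi^{-1}|R<\rho,\qquad\eta\le t_0/2,\qquad\eta R<(1-\tau)\rho.
\]
Note that $t_0$ depends neither on $\tau$ nor on $V$.

Apply Lemma \ref{wall} in $U=\xi V$, with $K_0\supset\xi\Sigma_0$. Write the closed set attached to $O$ as $\xi\Gamma$. Take $\delta$ so small that the closed $2\Lambda\delta$-neighborhood of $\partial\Gamma$ lies in $\xi^{-1}O$.

By (G$_1$) and (G$_3$), Proposition \ref{rough} applies to $w_j=\xi^{-1}u_j$. Let $\tilde u_j$ be $\xi\tilde w_j$ on $L$, $l_\xi$ on $V\cap\Gamma$, and $u_j$ on the rest of $V$. We define
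\[
v_j=\tau\,h\circ\tilde u_j.
\]
For $j$ large, $v_j$ has the required values near $\Sigma_0$ and $\Sigma_1$.

On $L\setminus\Gamma$, the map $\tilde u_j$ is a $\Lambda|\xi||\xi^{-1}|$-copy of $u_j$. It takes values in $O$, where $|\nabla h|\le2t_0$. By \eqref{copy}, $|\nabla v_j|<\rho$ there, so $\nabla v_j\in\frac12\C$. Almost everywhere else $\nabla\tilde u_j\in\overline\C$, and therefore
\[
\nabla v_j\in\tau\overline\C+B(0,(1-\tau)\rho)\subset\tau\overline\C+\tfrac{1-\tau}2\C\subset\tfrac{1+\tau}2\C.
\]

Finally, $|\nabla h|\le2$ and $\det\nabla h\ge(t_0/2)^3$. By (G$_2$), $G(\nabla v_j)$ is at most a constant times $G(\nabla\tilde u_j)$, and this constant depends neither on $\tau$ nor on $V$. By \eqref{copy} and $G\ge1$, the integral of $G(\nabla\tilde u_j)$ over $V$ is at most a similar constant times that of $G(\nabla u_j)$. This is the energy estimate.

If $\C=\MM$, take $h=\id$ and $O=U$ in the same construction.\qed

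\section{Proof of Lemma \ref{shrinking}}\label{shrink}

Put $d=t''-t'$. Suppose first that $d\ge4/M$. Let $\phi$ be multiplication by $r$ on $Q_{t'+1/M}$ and the identity outside $Q_{t''-1/M}$, and interpolate affinely along rays in between. Then $\mathrm{Lip}\,\phi\le C/d$, $\mathrm{Lip}\,\phi^{-1}\le C/r$, and $\det\nabla\phi=r^3$ on $Z(t')$, which is enough.

From now on $M<4/d$. We call a quantity \emph{polynomial} if it is at most $Cd^{-C}$, where the constants depend only on $p$. By Morrey's inequality there is a polynomial integer $n\ge100$ such that, in $S$,
\begin{equation}\label{mesh}
|x-x'|\le10/n\quad\Longrightarrow\quad|w(x)-w(x')|<d/10.
\end{equation}

\subsection{The case $s<\frac12$}
Consider the closed cubes of the grid of mesh $1/n$, and call a cube occupied if it meets $Z(t')$. Each maximal row of occupied cubes in the $x_1$-direction forms, together with the next cube of that row, a box $R$. These boxes have disjoint interiors and cover $Z(t')$. By \eqref{mesh} they lie in $Z(t'')$.

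Let $z$ be the center of the unoccupied cube of $R$, and let $\kappa=1/(20n)$. Then $z+\kappa(R-z)$ lies in this cube. Define
\[
\phi(z+\lambda y)=z+\psi(\lambda)y\qquad(y\in\partial R-z,\ 0\le\lambda\le1),
\]
where $\psi$ is piecewise affine with $\psi(0)=0$, $\psi(\kappa)=1-r/2$ and $\psi(1)=1$. Put $\phi=\id$ outside the boxes.

Both $\mathrm{Lip}\,\phi$ and $r\,\mathrm{Lip}\,\phi^{-1}$ are polynomial. On $Z(t')$ we have $\lambda>\kappa$, so $\det\nabla\phi=\psi'(\psi/\lambda)^2\le r/\kappa^2$. This proves the lemma with $e=1$.

In the rest of the section $s\ge\frac12$, so that $|\nabla w|^4/\det\nabla w\in L^1(S)$.

\subsection{Level sets}

\begin{lemma}\label{level}
For $t\in[2,3]$, the sets $Z(t)$ and $\RR^3\setminus Z(t)$ are connected. For almost every such $t$, the map $w$ is a homeomorphism from $\Sigma_t=\{\|w\|=t\}$ onto $\partial Q_t$.
\end{lemma}

\begin{proof}
Let $S'=\{\frac32\le\|y\|\le\frac72\}$. If $U\Subset S$ is open and $y\notin w(\partial U)$, then
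\[
\int_U\varphi(w)\det\nabla w\,dx=\deg(w,U,y)\int\varphi\,dy
\]
for every continuous $\varphi$ supported close to $y$ (see \cite{FG}). Hence the degree is at least $1$ when $y\in w(U)$.

For $y\in S'$ the total degree is $1$, because $w$ is close to the identity. So the fiber $w^{-1}(y)$ is nonempty and connected. Since $w$ is proper over $S'$, preimages of connected subsets of $S'$ are connected. This gives the first assertion. We also get $\int_{w^{-1}(E)}\det\nabla w\,dx=|E|$ for Borel sets $E\subset S'$.

Let $\nu$ be the image under $w$ of the measure $(|\nabla w|^4/\det\nabla w)\,dx$. It is finite and absolutely continuous. Hence $\nu(B(y,\rho))=o(\rho)$ for all $y$ outside a set of zero one-dimensional Hausdorff measure \cite[\S2.4.3]{EG}. Almost every $\partial Q_t$ misses this set. It therefore suffices to show that the fiber over a point $y$ with this property and $2\le\|y\|\le3$ is a single point.

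By the Cauchy--Schwarz inequality,
\[
\int_{\{|w-y|<\rho\}}|\nabla w|^2dx\le\big(C\rho^3\,\nu(B(y,\rho))\big)^{1/2}=o(\rho^2).
\]
Let $\varphi_\rho=\ln\min\{\max\{|w-y|,\rho\},\frac1{10}\}$. Summing over dyadic scales gives
\begin{equation}\label{small}
\int_S|\nabla\varphi_\rho|^2dx=o(\ln(1/\rho))\qquad(\rho\to0).
\end{equation}

Suppose that the fiber is not a point. Being connected, it meets the planes $\{x_i=\lambda\}$ for some $i$ and all $\lambda$ in an interval. In such a plane, consider circles centered at a point of the fiber. We have $\varphi_\rho=\ln\frac1{10}$ on the circle of radius $\frac12$. For small $\rho$, H\"older continuity gives $\varphi_\rho=\ln\rho$ on the circle of radius $\rho^C$. The capacity of a planar annulus then bounds the Dirichlet integral of $\varphi_\rho$ in this plane from below by $c\ln(1/\rho)$. Integrating in $\lambda$ contradicts \eqref{small}.
\end{proof}

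\subsection{A polyhedral sphere}
We use two classical facts.
\begin{itemize}
\item \emph{Bing's theorem} \cite{Bi}: every topological embedding of the $2$-sphere in $\RR^3$ is a uniform limit of embeddings with polyhedral image.
\item \emph{Kneser's normalization} \cite[\S3.3]{Ma}: a polyhedral sphere in general position with respect to a triangulation can be replaced by a finite union of disjoint normal spheres, so that the number of its points on each edge does not increase and keeps its parity. A surface is normal if it meets each tetrahedron in triangles and quadrilaterals with vertices on distinct edges.
\end{itemize}

\begin{lemma}\label{sphere}
There are a number $t$ in the middle third of $[t',t'']$ and a polyhedral sphere $\Sigma$ which surrounds $Q_1$ and lies within distance $2/n$ of $\Sigma_t$. It has a polynomial number of triangles. After a translation, its vertices have rational coordinates with polynomial denominators.
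\end{lemma}

\begin{proof}
\emph{Step 1: few crossings.} Let $\mathcal T$ be a translate of the triangulation cut out by the planes $x_i\in\frac1n\ZZ$ and $x_i-x_j\in\frac1n\ZZ$. Let $E$ be the union of its edges contained in $\{\frac32<\|x\|<\frac72\}$. By Fubini's theorem we can choose the translation so that:
\begin{itemize}
\item $w$ is absolutely continuous on each edge of $E$, with total variation at most $Cn^2M$ on $E$;
\item at almost every $x\in E$, the map $w$ is differentiable, $\det\nabla w(x)>0$, and $w(x)$ lies on none of the planes $y_i=\pm y_j$ with $i\ne j$.
\end{itemize}
Apply the one-dimensional area formula to $\|w\|$ on $E$. We find $t$ in the middle third of $[t',t'']$, for which Lemma \ref{level} holds, such that $\Sigma_t$ meets the edges in at most $Cn^2M/d$ points $x_i$. Each $x_i$ is interior to an edge and has the properties just listed. The derivative of $\|w\|$ along the edge does not vanish at $x_i$.

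\emph{Step 2: a polyhedral sphere with the same crossings.} Let $\iota:\partial Q_t\to\Sigma_t$ be the inverse of $w$, and let $y_i=w(x_i)$. Choose affine coordinates $z$ centered at $y_i$ in which $\partial Q_t$ is locally the plane $\{z_3=0\}$ and the third axis is tangent to the image of the edge. Near $x_i$, use the pull-back of these coordinates by the affine tangent map of $w$. Then the edge lies on the third axis, and $\iota(z)=z+o(|z|)$.

For small $\rho$, the boxes $R_i=\{\|z\|\le\rho\}$ about the points $x_i$ are disjoint and meet the edges of $\mathcal T$ only along this axis. Moreover $\|\iota(z)-z\|<\rho/10$ on the square $\{\|z\|\le2\rho\}$ about $y_i$, and $\iota$ maps the rest of $\partial Q_t$ outside $R_i$. By Bing's theorem there is an embedding $\iota'$ with the same properties whose image is polyhedral, is transverse to each $\partial R_i$, and meets the edges only in the interiors of the boxes.

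The set $\iota'^{-1}(\partial R_i)$ consists of finitely many Jordan curves in the annulus $\{0.9\rho<\|z\|<1.1\rho\}$. Their images lie on the lateral faces of $R_i$. An image winds around the axis exactly when the curve surrounds $y_i$.

Remove all these curves from $\partial Q_t$. Let $F$ be the closure of the component which contains the exterior of the squares. Then $\iota'(F)$ avoids the interiors of the boxes. For each $i$, exactly one boundary curve of $F$ surrounds $y_i$.

Each boundary curve of $\iota'(F)$ on $\partial R_i$ bounds a disc in $\partial R_i$ which avoids the top face. Push these discs into $R_i$, the larger ones deeper, and attach them to $\iota'(F)$. We obtain an embedded polyhedral sphere which crosses the edges exactly once in each $R_i$, and nowhere else.

\emph{Step 3: normalization.} Put this sphere in general position and normalize it. Take an edge path from a vertex in $Q_1$ to a vertex outside $Q_4$. It crosses $\Sigma_t$ an odd number of times. So it crosses one of the normal spheres, $\Sigma$, an odd number of times.

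The sphere $\Sigma$ lies in tetrahedra having an edge that meets $\Sigma_t$. Hence it is within distance $2/n$ of $\Sigma_t$, and it surrounds $Q_1$. It has a polynomial number of normal discs.

Finally, space the points of $\Sigma$ equally on each edge. Make each normal triangle flat, and make each quadrilateral out of two flat triangles, using corresponding diagonals for parallel quadrilaterals. This standard straightening keeps $\Sigma$ embedded and gives the required vertices.
\end{proof}

\subsection{A collar}

\begin{lemma}\label{collar}
There is an embedding $\mathfrak c:S^2\times[-1,1]\to\RR^3$, with image within distance $2/n$ of $\Sigma$, whose slices surround $\Sigma$. It changes the lengths of curves by a factor at most $\exp(Cd^{-C})$.
\end{lemma}

\begin{proof}
Let $D$ be the compact region bounded by $\Sigma$. Take a grid cube containing $Q_4$ and contained in $Q_5$. Cut it by the planes defining $\mathcal T$ and by the planes of the triangles of $\Sigma$, and subdivide the resulting cell complex barycentrically. In this triangulation $D$ is a full subcomplex.

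The number of simplices is polynomial. In the translated coordinates, the vertices are rational with a polynomial number of digits. So each tetrahedron has volume at least $\exp(-Cd^{-C})$. It is therefore the image of the standard tetrahedron under an affine map with bi-Lipschitz constant at most $\exp(Cd^{-C})$.

Let $f$ be affine on each simplex, equal to $1$ at the vertices in $D$ and to $0$ at the others. Then $\{f\ge\frac12\}$ is a regular neighborhood of $D$. Its boundary $\Sigma'=\{f=\frac12\}$ is a parallel copy of $\Sigma$, hence a sphere \cite[Chapter 3]{RoS}.

In a tetrahedron, each point of $\Sigma'$ is uniquely of the form $\frac12(x+y)$, with $x$ in the face $\{f=1\}$ and $y$ in the face $\{f=0\}$. The formula
\[
\left(\tfrac12(x+y),\lambda\right)\longmapsto\tfrac{2-\lambda}4x+\tfrac{2+\lambda}4y
\]
defines a homeomorphism from $\Sigma'\times[-1,1]$ onto $\{\frac14\le f\le\frac34\}$. It is affinely invariant, and it is bi-Lipschitz in the standard tetrahedron. So it has the required length distortion.

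It remains to parametrize $\Sigma'$. Splitting its quadrilaterals along diagonals turns it into a simplicial sphere with a polynomial number $m$ of vertices. By \cite{FPP}, its graph has a planar straight-line drawing with vertices on the $(2m-4)\times(m-2)$ integer grid. Map the bounded faces affinely onto the triangles of the drawing, and the remaining face affinely onto a second copy of the outer triangle. This identifies $\Sigma'$ with a doubled triangle, with distortion at most $\exp(Cd^{-C})$. The doubled triangle is equivalent to $S^2$ with polynomial distortion.
\end{proof}

\subsection{Shrinking the inside of a collar}
The next lemma is Brown's argument \cite{Bro}, with the constants tracked.

\begin{lemma}\label{brown}
Let $\mathfrak c:S^2\times[-1,1]\to Q_4$ be an embedding which changes lengths by a factor at most $K\ge2$. Let $P$ and $E$ be the bounded and the unbounded component of the complement of $\mathfrak c(S^2\times]-1,1[)$, and assume that $B(0,1)\subset P$. Then there is a $K^C$-bi-Lipschitz homeomorphism $\gamma$ of $\RR^3$, equal to the identity on $E$, with $\gamma(P)\subset B(0,\frac12)$.
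\end{lemma}

\begin{proof}
We work on $S^3=\RR^3\cup\{\infty\}$ with the spherical metric, and we add $\infty$ to $E$. A quantity is \emph{controlled} if it lies between $K^{-C}$ and $K^C$.

Let $\rho\le\frac1{10}$ be controlled and let $\dist(x,y)\ge3\rho$. There is a homeomorphism $\kappa[x,y,\rho]$ of $S^3$, with controlled bi-Lipschitz constant, which fixes $B(x,\rho/2)\cup B(y,\rho/2)$ pointwise and maps $S^3\setminus B(x,\rho)$ into $B(y,\rho)$. To see this, make the two fixed balls concentric by a M\"obius map and use a radial map.

Define $\pi:S^3\to S^3$ by collapsing $P$ and $E$ to two poles $z_P$ and $z_E$, and by sending the slices of the collar to the parallels, with latitude proportional to the collar parameter. The derivative of $\pi$ is at most $K^C$. The same holds for $\pi^{-1}$ at controlled distance from the poles.

Choose $x_0\in\mathfrak c(S^2\times\{0\})$ and a small open ball $\beta$ about $x_0$, of controlled radius $\rho_0$, such that $4\beta\subset\mathfrak c(S^2\times]-\frac12,\frac12[)$. Let $D=S^3\setminus\beta$.

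\emph{Step 1.} Let $\kappa_1=\kappa[\pi(x_0),z_E,\rho_1]$, where $\rho_1$ is controlled and $B(\pi(x_0),\rho_1)\subset\pi(\beta)$. Then $\kappa_1\pi(D)\subset B(z_E,\frac1{10})$. Define $f$ on $D$ by
\[
f=\pi^{-1}\kappa_1\pi\ \hbox{ on }D\setminus E,\qquad f=\id\ \hbox{ on }E.
\]
The map $f$ is the identity wherever $\pi\in B(z_E,\rho_1/2)$. Elsewhere $\pi^{-1}$ is evaluated at controlled distance from the poles. So the derivative of $f$ is at most $K^C$.

Further, $f(D)$ misses $\beta$, $f$ sends $P$ to the single point $y_0=\pi^{-1}\kappa_1(z_P)$, and $f$ embeds $D\setminus P$ in the complement of $y_0$. At controlled distance from $y_0$, the derivative of $f^{-1}$ is at most $K^C$. Since $\pi(D\setminus E)\supset B(z_P,\frac1{10})$, the set $f(D\setminus E)$ contains a ball $B(y_0,\rho_2)$ of controlled radius $\rho_2\le\rho_0$.

\emph{Step 2.} Let $\kappa_2=\kappa[x_0,y_0,\rho_2]$. Then $\kappa_2f(D)\subset B(y_0,\rho_2)$. Define $g$ on $D$ by
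\[
g=f^{-1}\kappa_2f\ \hbox{ on }D\setminus P,\qquad g=\id\ \hbox{ on }P.
\]
The map $g$ is the identity wherever $f\in B(y_0,\rho_2/2)$. Elsewhere both $f$ and $\kappa_2f$ stay at distance at least $\rho_2/2$ from $y_0$. Hence $g$ is an embedding of $D$ in $S^3\setminus E$, locally bi-Lipschitz with a controlled constant.

\emph{Step 3.} Let $\kappa_3=\kappa[x_0,0,4\rho_0]$. It fixes $2\beta$ pointwise. If $\rho_0$ is small, it maps $P$ into the Euclidean ball $B(0,\frac12)\subset P$. Set $\gamma=g\kappa_3g^{-1}$ on $g(D)$, and $\gamma=\id$ elsewhere.

This is a homeomorphism of $S^3$ with controlled bi-Lipschitz constant. It is the identity on $E$, and $\gamma(P)=\kappa_3(P)$. Since $\gamma$ is the identity outside $Q_4$, the Euclidean bounds follow.
\end{proof}

\subsection{End of the proof}
The collar of Lemma \ref{collar} lies within distance $4/n$ of $\Sigma_t$. By \eqref{mesh}, it is contained in $\{t'<\|w\|<t''\}$. It surrounds $Q_1$. By the connectedness in Lemma \ref{level}, $Z(t')\subset P$ and $\RR^3\setminus Z(t'')\subset E$.

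Let $\gamma$ be given by Lemma \ref{brown}. Let $\psi$ be multiplication by $r$ on $B(0,\frac12)$ and the identity outside $B(0,1)$, interpolated affinely along rays. Then $\phi=\psi\circ\gamma$ is the identity outside $Z(t'')$. With $K'=\exp(Cd^{-C})$ we have $\mathrm{Lip}\,\phi\le K'$, $\mathrm{Lip}\,\phi^{-1}\le K'/r$, and $\det\nabla\phi\le K'r^3$ a.e.\ in $Z(t')$. This proves Lemma \ref{shrinking} with $e=3$.\qed

\begin{thebibliography}{AM11}
\bibitem[AM09]{AM} O.~Anza Hafsa, J.-P.~Mandallena, \emph{Homogenization of singular integrals in $W^{1,\infty}$}, arXiv:0912.5408.
\bibitem[AM11]{AM11} O.~Anza Hafsa, J.-P.~Mandallena, \emph{Homogenization of nonconvex integrals with convex growth}, J. Math. Pures Appl. 96 (2011).
\bibitem[AMZ]{AMZ} O.~Anza Hafsa, J.-P.~Mandallena, H.~Zorgati, \emph{Homogenization of unbounded integrals with quasiconvex growth}, arXiv:1307.1852.
\bibitem[Ba77]{Ba77} J.~M.~Ball, \emph{Convexity conditions and existence theorems in nonlinear elasticity}, Arch. Rational Mech. Anal. 63 (1977).
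\bibitem[Ba02]{Ba02} J.~M.~Ball, \emph{Some open problems in elasticity}, in Geometry, Mechanics, and Dynamics, Springer, 2002.
\bibitem[BKa]{BKa} B.~Bene\v sov\'a, M.~Kampschulte, \emph{Gradient Young measures generated by quasiconformal maps in the plane}, arXiv:1409.1552.
\bibitem[BK]{BK} B.~Bene\v sov\'a, M.~Kru\v z\'\i k, \emph{Characterization of gradient Young measures generated by homeomorphisms in the plane}, arXiv:1308.3377.
\bibitem[BKS]{BKS} B.~Bene\v sov\'a, M.~Kru\v z\'\i k, A.~Schl\"omerkemper, \emph{A note on locking materials and gradient polyconvexity}, arXiv:1706.04055.
\bibitem[Bi]{Bi} R.~H.~Bing, \emph{Approximating surfaces with polyhedral ones}, Ann. of Math. 65 (1957).
\bibitem[Bra]{Br} A.~Braides, \emph{Homogenization of some almost periodic coercive functional}, Rend. Accad. Naz. Sci. XL Mem. Mat. 9 (1985).
\bibitem[Bro]{Bro} M.~Brown, \emph{A proof of the generalized Schoenflies theorem}, Bull. Amer. Math. Soc. 66 (1960).
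\bibitem[CD]{CD} S.~Conti, G.~Dolzmann, \emph{On the theory of relaxation in nonlinear elasticity with constraints on the determinant}, Arch. Ration. Mech. Anal. 217 (2015).
\bibitem[DG]{DG} M.~Duerinckx, A.~Gloria, \emph{Stochastic homogenization of nonconvex unbounded integral functionals with convex growth}, Arch. Ration. Mech. Anal. 221 (2016).
\bibitem[EK]{EK} R.~D.~Edwards, R.~C.~Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).
\bibitem[EM]{EM} Y.~Eliashberg, N.~Mishachev, \emph{Introduction to the $h$-principle}, Amer. Math. Soc., 2002.
\bibitem[EG]{EG} L.~C.~Evans, R.~F.~Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.
\bibitem[FG]{FG} I.~Fonseca, W.~Gangbo, \emph{Degree theory in analysis and applications}, Oxford Univ. Press, 1995.
\bibitem[FPP]{FPP} H.~de Fraysseix, J.~Pach, R.~Pollack, \emph{How to draw a planar graph on a grid}, Combinatorica 10 (1990).
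\bibitem[Ge]{Ge} A.~N.~Gent, \emph{A new constitutive relation for rubber}, Rubber Chem. Technol. 69 (1996).
\bibitem[Hi]{Hi} M.~W.~Hirsch, \emph{Immersions of manifolds}, Trans. Amer. Math. Soc. 93 (1959).
\bibitem[Ma]{Ma} S.~Matveev, \emph{Algorithmic topology and classification of 3-manifolds}, Springer, 2003.
\bibitem[M\"u]{Mu} S.~M\"uller, \emph{Homogenization of nonconvex integral functionals and cellular elastic materials}, Arch. Rational Mech. Anal. 99 (1987).
\bibitem[NS]{NS} S.~Neukamm, M.~Sch\"affner, \emph{Quantitative homogenization in nonlinear elasticity for small loads}, Arch. Ration. Mech. Anal. 230 (2018).
\bibitem[OA]{OA} OpenAI, \emph{Strong diffeomorphic approximation in three dimensions for $p>2$}, preprint, 2026, github.com/openai/math.
\bibitem[RoS]{RoS} C.~P.~Rourke, B.~J.~Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.
\bibitem[RS]{RS} M.~Ruf, M.~Sch\"affner, \emph{Upper bounds for the homogenization problem in nonlinear elasticity: the incompressible case}, arXiv:2405.12877.
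\bibitem[Su]{Su} D.~Sullivan, \emph{Hyperbolic geometry and homeomorphisms}, in Geometric Topology, Academic Press, 1979.
\end{thebibliography}
\end{document}
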